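\documentclass[12pt,twoside,reqno]{amsart}
\usepackage{amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\def\Z{\mathbb Z}
\def\F{\mathbb F}
\def\PP{\mathbb P}
\def\EE{\mathbb E}
\def\RR{\mathcal R}
\DeclareMathOperator{\disc}{disc}
\DeclareMathOperator{\Res}{Res}

\title{Discriminants and Galois Groups \\ for Random Polynomials}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that the discriminant of a random polynomial of degree $n$ with independent, identically distributed, non-constant integer coefficients is a square with probability tending to zero. For bounded coefficients this probability is $O(n^{-1}\log^{19}n)$. This removes the alternating group from the known theorems on Galois groups of random polynomials of bounded height.
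\end{abstract}

\section{Introduction}\label{sec1}

A typical integer polynomial of degree $n$ is expected to have Galois group $S_n$. When $n$ is fixed and the coefficients grow, this is a theorem of van der Waerden. The opposite regime, in which the coefficients are bounded and $n\to\infty$, goes back to Odlyzko and Poonen \cite{OP} and Konyagin \cite{K}. The standard model is
\begin{equation}\label{model}
f(x)=A+X_1x+\dots+X_{n-1}x^{n-1}+Bx^n,
\end{equation}
where $A,B$ are fixed non-zero integers and the $X_j$ are independent integer-valued random variables.

Bary-Soroker and Kozma \cite{BK} showed that the Galois group contains $A_n$ with high probability when $f$ is monic and the other coefficients are uniform in $\{1,\dots,210\}$. Bary-Soroker, Koukoulopoulos and Kozma \cite{BKK} extended this to any interval of at least $35$ integers. Breuillard and Varj\'u \cite{BV} treated all finitely supported laws, assuming the Riemann hypothesis for Dedekind zeta functions (GRH).

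None of these theorems decides between $A_n$ and $S_n$. To do so one has to show that $\disc f$ is rarely a square, a problem already discussed in \cite{BK}. Bary-Soroker and Goldgraber \cite{BG} solved it for coefficients uniform in an interval whose length tends to infinity, however slowly, and recorded the bounded case as open. We are not aware of any earlier bound tending to zero in that case. Our main result is the following; zero counts as a square.

\begin{theorem}\label{t1}
Let the $X_j$ in \eqref{model} be identically distributed and non-constant. Then

(i) $\PP(\disc f\text{ is a square})\to0$ as $n\to\infty$;

(ii) if the $X_j$ are bounded, this probability is $O(n^{-1}\log^{19}n)$.
\end{theorem}

\begin{corollary}\label{c1}
(i) Fix a set of at least $35$ consecutive integers. Choose uniformly a monic polynomial of degree $n$ whose other coefficients lie in this set and whose constant term is non-zero. Its Galois group is $S_n$ with probability $1-O(n^{-c})$ for some $c>0$.

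(ii) Assume GRH. For bounded, identically distributed, non-constant $X_j$, the Galois group of $f$ is $S_n$ with probability tending to one. If $A=B=1$ and the $X_j$ are uniform in $\{0,1\}$, this probability is
$$1-\sqrt{2/(\pi n)}+O(n^{-1}\log^{19}n).$$
\end{corollary}

\begin{remark}
Theorem \ref{t1} is unconditional. The irreducibility of $f$, and with it the hypotheses of Corollary \ref{c1}, come from \cite{BKK} and \cite{BV}. We do not claim that the rate in Theorem \ref{t1} is optimal.
\end{remark}

We look for a prime that divides $\disc f$ exactly once. A double root modulo $p$ occurs with probability about $1/p$, and $\sum 1/p$ diverges. The difficulty is to exclude further multiple roots, which may have large degree over $\F_p$.

For this we use the idea by which Abakumov and Poltoratski \cite{AP} proved the cyclicity of random power series. One resamples only the coefficients in a sparse, arithmetically chosen set. The difference of the two copies is lacunary, and a deterministic theorem on lacunary objects then shows that the copies can share the exceptional property only by agreeing on that set.

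In Section \ref{sec2} the set is $p\Z$ and the difference is a $p$-th power modulo $p$. This proves part (i) of Theorem \ref{t1}. The use of $p$-th powers to separate a polynomial from its derivative is due to Poonen \cite{P}.

Section \ref{sec3} proves part (ii). It needs primes as large as $\exp(n^{1-o(1)})$, for which $p\Z$ is useless. There we resample along short-step progressions, as Konyagin did in \cite{K}. We also compare many resampled copies at once, by means of the tangency bound of Ellenberg, Solymosi and Zahl \cite{ESZ}.

\section{Multiple factors modulo a fixed prime}\label{sec2}

In this section the variables $X_1,X_2,\dots$ are independent but need not be bounded or identically distributed. A tilde denotes an independent copy. If $\RR$ is a finite quotient ring of $\Z[x]$, we write $\theta$ for the image of $x$. Characters of $\RR$ are additive. We use repeatedly the inversion formula
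$$\PP(Y=\xi)=|\RR|^{-1}\sum_\chi\overline{\chi(\xi)}\,\EE\chi(Y).$$

The next result is more general than part (i) of Theorem \ref{t1}.

\begin{theorem}\label{t2}
For a prime $p$ put
$$\epsilon_p=\inf_j\big(1-\max_{b}\PP(X_j\equiv b \bmod p)\big).$$
If $\sum_{\epsilon_p>0}1/p=\infty$, then with probability tending to one some prime divides $\disc f$ exactly once.
\end{theorem}

The proof needs three lemmas. The first is a standard local criterion, the second concerns small moduli, and the third contains the resampling argument.

\begin{lemma}\label{local}
Let $n\ge3$, let $p\nmid B$ be an odd prime, and let $a\in\Z$. Suppose that modulo $p$ the root $a$ of $f$ has multiplicity exactly two, that all other roots in $\overline\F_p$ are simple, and that $p^2\nmid f(a)$. Then $p$ divides $\disc f$ exactly once.
\end{lemma}

\begin{proof}
By Hensel's lemma $f=qg$ over $\Z_p$, where $q=(x-a)^2+u(x-a)+v$ and $p\mid u,v$. The numbers $g(a)$, $\disc g$ and $\Res(q,g)$ are units. Hence $v$ has valuation one, and so has $\disc f=(u^2-4v)\disc g\,\Res(q,g)^2$.
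\end{proof}

\begin{lemma}\label{small}
Suppose that $\theta$ is a unit of $\RR$, that $1,\theta,\dots,\theta^{k-1}$ generate $\RR$ additively, and that $q\RR=0$ for an integer $q$ all of whose prime factors have $\epsilon_p>0$. Then every non-trivial character satisfies
$$|\EE\chi(f(\theta))|\le\exp(-c\lfloor (n-1)/k\rfloor),$$
where $c>0$ depends only on $q$ and on these $\epsilon_p$.
\end{lemma}

\begin{proof}
Any $k$ consecutive powers of $\theta$ generate $\RR$, so for one of them $\zeta=\chi(\theta^j)\neq1$. Some prime $p\mid q$ divides the order of $\zeta$, and $X_j\not\equiv\tilde X_j \bmod p$ with probability at least $\epsilon_p$. Therefore
$$|\EE\zeta^{X_j}|^2=\EE\operatorname{Re}\zeta^{X_j-\tilde X_j}\le1-\epsilon_p(1-\cos(2\pi/q)).$$
Multiply over disjoint blocks of $k$ indices.
\end{proof}

\begin{lemma}\label{tail}
Fix $k_0\geq1$ and a prime $p$ with $\epsilon_p>0$. The probability that $f \bmod p$ is divisible by $d^2$ for some irreducible $d\in\F_p[x]$ of degree greater than $k_0$ is at most $p^{-k_0}+o(1)$.
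\end{lemma}

\begin{proof}
Put $t=\lfloor n^{1/4}\rfloor$. For monic $d$ of degree $k\in(k_0,t]$, Lemma \ref{small} applied to $\F_p[x]/(d^2)$ gives $\PP(d^2\mid f)\le p^{-2k}+e^{-c\sqrt n}$ for large $n$. There are at most $p^k$ such $d$ in each degree, so together they contribute at most $p^{-k_0}+o(1)$.

For $\deg d>t$, freeze all coefficients except $X_p,X_{2p},\dots,X_{tp}$. This fixes $f'\bmod p$. It is non-zero outside an event of probability at most $(1-\epsilon_p)^{(n-1)/2}$. If $d^2\mid f$ then $d\mid f'$, which leaves at most $n$ candidates for $d$.

Fix a candidate, and suppose that two choices of the free coefficients both make $f$ divisible by $d$. The difference of the two polynomials has the form
$$\sum_{i=1}^t s_ix^{ip}=\Big(\sum_{i=1}^t s_ix^i\Big)^p\quad\text{in }\F_p[x].$$
Since $d$ is irreducible and $\deg d>t$, all $s_i$ vanish. So the condition $d\mid f$ determines the free coefficients modulo $p$, and it has probability at most $(1-\epsilon_p)^t$. Finally, $n(1-\epsilon_p)^t\to0$.
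\end{proof}

\begin{proof}[Proof of Theorem \ref{t2}]
Fix $k_0$ and a finite set $\Pi$ of odd primes $p\nmid AB$ with $\epsilon_p>0$. For $p\in\Pi$ choose monic integer lifts of the monic irreducibles $d\ne x$ of degree at most $k_0$ over $\F_p$, lifting the linear ones to $x-a$ with $0<a<p$. Let $G_p$ be the product of the cubes of these lifts.

Let $E_p$ be the event that, for some $0<a<p$, the root $a$ of $f\bmod p$ has multiplicity exactly two, $p^2\nmid f(a)$, and no other $d\neq x$ of degree at most $k_0$ satisfies $d^2\mid f$. This event depends only on the image of $f$ in $\Z[x]/(p^2,G_p)$. By Lemma \ref{small} the image of $f$ in the product of these rings tends in law to the uniform distribution.

Under the uniform distribution the events $E_p$ are independent. By the Chinese remainder theorem and the identity $\prod_d(1-p^{-2\deg d})=1-1/p$, the probability of $E_p$ is at least
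$$(p-1)\,p^{-2}(1-1/p)^2\,(1-1/p)\ge\frac1{6p}.$$
If $E_p$ occurs and the event of Lemma \ref{tail} does not, then Lemma \ref{local} applies. Hence the upper limit of the probability that no prime divides $\disc f$ exactly once is at most
$$\prod_{p\in\Pi}\Big(1-\frac1{6p}\Big)+\sum_{p\in\Pi}p^{-k_0}.$$
Let $k_0\to\infty$ and then enlarge $\Pi$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t1}(i)]
Let $b$ be the difference of two distinct values that $X_1$ takes with positive probability. Then $\epsilon_p>0$ for all $p\nmid b$, and Theorem \ref{t2} applies.
\end{proof}

\section{Large primes}\label{sec3}

From now on the $X_j$ are identically distributed and non-constant, and $|A|,|B|,|X_j|\le H$. Put $\rho=\max_b\PP(X_1=b)<1$. Constants may depend on $H$ and on the law of $X_1$, and $n$ is assumed large.

\begin{theorem}\label{t3}
With probability $1-O(n^{-1}\log^{19}n)$ some prime divides $\disc f$ exactly once.
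\end{theorem}

We fix the parameters
$$\lambda=\log n,\quad r_0=\lceil\lambda^5\rceil,\quad m=\lfloor n/10\rfloor,\quad L=\lfloor n/\lambda^{10}\rfloor,$$
$$Q=\exp(30n/\lambda^{11}),\quad K=\lceil6\lambda/\log(1/\rho)\rceil,$$
and let $\Pi$ be the set of primes with $\lambda^7\le\log p\le n/\lambda^{12}$.

We write $\Phi_e$ for the cyclotomic polynomials, and recall that $\varphi(e)\le s$ implies $e\le2s^2$. We write $M$ for the Mahler measure, and use the standard bounds
$$M(g)\le\|g\|_1\le2^{\deg g}M(g),\qquad |\Res(h,g)|\le M(h)^{\deg g}\|g\|_1^{\deg h}.$$
Two deeper results are needed.

\begin{theorem}\label{dob}\cite{D}
If $\beta\ne0$ is algebraic of degree $d$ and is not a root of unity, then $\log M(\beta)\ge c(\log 2d)^{-3}$, where $c>0$ is absolute.
\end{theorem}

\begin{theorem}\label{ss}\cite{SS}
If $b_1,\dots,b_t$ are distinct positive reals, then $\sum\pm b_i$, with independent fair signs, takes any given value with probability $O(t^{-3/2})$.
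\end{theorem}

The first lemma supplies the rigidity of lacunary polynomials. Its argument is the one used in \cite{K,BV}.

\begin{lemma}\label{lac}
(a) Let $\beta\in\mathbb C\setminus\{0\}$ not be a root of unity. For some $1\le r\le r_0$, the number $\beta^r$ is not a root of any non-zero integer polynomial of degree at most $n$ with coefficients in $[-4H,4H]$.

(b) Let $p\in\Pi$, and let $\alpha\in\overline\F_p\setminus\{0\}$ not be a root of any $\Phi_e$ with $\varphi(e)\le K$. For every interval $I$ of at least $m$ indices and every $y$,
$$\PP\Big(\sum_{j\in I}X_j\alpha^j=y\Big)\le n^{-6}.$$
\end{lemma}

\begin{proof}
(a) Suppose not. Then $\deg\beta\le n$. If $r$ is prime and $\deg\beta^r<\deg\beta$, then $\zeta\beta$ is conjugate to $\beta$ for a primitive $r$-th root of unity $\zeta$. It follows that $\deg\beta^{sr}\le\frac12\deg\beta^s$ whenever $r\nmid s$. So there are at most $\log_2n$ such primes, and some prime $r\in[r_0/2,r_0]$ has $\deg\beta^r=\deg\beta$. Then $M(\beta)^r=M(\beta^r)\le4H(n+1)$, which contradicts Theorem \ref{dob}.

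(b) Suppose that for each $r\le r_0$ there is a non-zero integer polynomial $g_r$ of degree less than $K$, with coefficients in $[-2H,2H]$, such that $g_r(\alpha^r)=0$. Let $h$ be a non-constant irreducible factor of $g_1$ in $\Z[x]$ that vanishes at $\alpha$. The integer $\Res(h,g_r(x^r))$ is divisible by $p$ and is at most $(2HK)^{(r_0+1)K}<p$ in absolute value. So $h\mid g_r(x^r)$ for every $r\le r_0$. By (a), $h$ is $\pm x$ or $\pm\Phi_e$ with $\varphi(e)<K$, contrary to the hypothesis.

Take an $r$ for which no $g_r$ exists. Freeze all coefficients except $K$ of them, in a progression of step $r$ inside $I$. At most one choice of these gives the value $y$, and $\rho^K\le n^{-6}$.
\end{proof}

The next lemma is the bound of \cite{ESZ} for graphs of polynomials. We repeat their proof in order to record the dependence on the degree.

\begin{lemma}\label{tan}
Let $\mathcal F$ be a set of at most $s$ polynomials of degree at most $n$ over a field $k$, and put $D=\lceil2\sqrt s\,\rceil$. Assume that the characteristic is zero or exceeds $\max(n,D)$. Call $(\alpha,y,w)\in k^3$ a contact if $u(\alpha)=y$ and $u'(\alpha)=w$ for at least two $u\in\mathcal F$. Then there are at most $2nDs\le6ns^{3/2}$ contacts.
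\end{lemma}

\begin{proof}
Repeatedly delete a polynomial that takes part in at most $2nD$ contacts of the remaining family. If everything is deleted, we are done. Otherwise we reach a non-empty family $\mathcal F'$, each member of which takes part in more than $2nD$ contacts of $\mathcal F'$.

Consider the polynomials $P(x,y,w)$ of degree at most $nD$ in $x$ and total degree at most $D$ in $(y,w)$. They form a space of dimension greater than $s(2nD+1)$, and $\deg P(x,u,u')\le2nD$. So some non-zero $P$ in this space satisfies $P(x,u,u')=0$ for all $u\in\mathcal F'$. Choose one of least degree in $w$.

Let $u\neq v$ in $\mathcal F'$ have a contact over $\alpha$, and let $v-u$ vanish there to order $l$. Then $2\le l\le n$, and $v'-u'$ vanishes to order exactly $l-1$. By Taylor's formula,
$$0=P(x,v,v')-P(x,u,u')\equiv P_w(x,u,u')\,(v'-u')\pmod{(x-\alpha)^l}.$$
Thus $P_w(x,u,u')$ vanishes at $\alpha$. It has more than $2nD$ zeros, so it vanishes identically, for every $u\in\mathcal F'$.

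By minimality $P_w=0$, so $P$ does not involve $w$. Each $u\in\mathcal F'$ is then a root of $P(x,\cdot)$ in $k(x)$, whence $|\mathcal F'|\le D$. But then each member takes part in at most $nD$ contacts, a contradiction.
\end{proof}

By resampling, we turn this into a bound on multiple roots which involves no union over the possible roots.

\begin{lemma}\label{mult}
Let $U,V$ be independent random polynomials of degree at most $n$ over a field $k$, each taking finitely many values. Let $\Omega\subset k$, and let $N$ be a positive integer such that
$$\PP(U(\alpha)=y)\le\frac1{4N},\quad\PP(V(\alpha)=y)\le\frac1{4N}\qquad(\alpha\in\Omega,\ y\in k).$$
Assume that the characteristic is zero or exceeds $\max(n,4\sqrt N)$. Then the probability $\tau$ that $U+V$ is non-zero and has a multiple root in $\Omega$ is at most $34n/\sqrt N$.
\end{lemma}

\begin{proof}
Take independent copies $U_1,\dots,U_N$ and $V_1,\dots,V_N$. Whenever $U_i+V_j$ is non-zero and has a multiple root in $\Omega$, choose one, $\alpha$, by a rule depending only on $U_i+V_j$. Call the pair $(i,j)$ isolated if moreover $U_{i'}(\alpha)\ne U_i(\alpha)$ for all $i'\ne i$ and $V_{j'}(\alpha)\ne V_j(\alpha)$ for all $j'\ne j$. By independence, a given pair is isolated with probability at least $\tau/2$.

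Distinct isolated pairs give distinct contacts $(\alpha,U_i(\alpha),U_i'(\alpha))$ of the family $\{U_i\}\cup\{-V_j\}$. Hence $N^2\tau/2\le6n(2N)^{3/2}$ by Lemma \ref{tan}.
\end{proof}

Let $\mathcal Z$ be the set of pairs $\pi=(p,a)$ such that $p\in\Pi$, $0<a<p$, and $a$ has multiplicative order greater than $2n^2$ modulo $p$. Put
$$\RR_\pi=\F_p[x]/((x-a)^2),\qquad\RR_S=\prod_{\pi\in S}\RR_\pi\quad(S\subset\mathcal Z).$$
These are quotients of $\Z[x]$ in which $\theta$ and all $\Phi_e(\theta)$ with $e\le2n^2$ are units. For any finite quotient $\RR$ define
$$\kappa(\RR)=\PP(F(\theta)=0),\qquad\text{where }F=\sum_{j=1}^m(X_j-\tilde X_j)x^j.$$
Note that $\kappa(\RR)\le\kappa(\RR')$ if $\RR'$ is a quotient of $\RR$.

\begin{lemma}\label{coll}
For $0\le i\le15\lambda$ we have $\sum_{|S|=i}\kappa(\RR_S)\le n^{3i}+1$.
\end{lemma}

\begin{proof}
Call $F$ degenerate if it is zero or has a multiple complex root that is neither zero nor a root of unity. Split $F=U+V$ into its lower and upper halves. Let $\beta\ne0$ not be a root of unity, and take $r$ from Lemma \ref{lac}(a). Freezing the coefficients outside $r\Z$ shows that $U(\beta)$ and $V(\beta)$ take each value with probability at most $\rho^{m/(3r_0)}$. By Lemma \ref{mult}, $F$ is degenerate with probability at most $\exp(-cn/\lambda^5)$.

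Let $\nu(F)$ be the number of $\pi\in\mathcal Z$ for which $F$ vanishes in $\RR_\pi$. The sum to be estimated equals $\EE\binom{\nu(F)}i$. Since $|\mathcal Z|^i\le Q$, degenerate $F$ contribute at most $1$.

A non-degenerate $F$ is a product of a power of $x$, of cyclotomic polynomials, and of an integer polynomial $G$ without multiple roots. If $F$ vanishes in $\RR_\pi$, then so does $G$. In that case $G$ is non-constant and $p$ divides $\Res(G,G')$, a non-zero integer of size $e^{O(n^2)}$. This leaves at most $n^2$ primes in $\Pi$, each with at most $n$ values of $a$. So $\nu(F)\le n^3$.
\end{proof}

We turn to equidistribution. Consider finite quotients $\RR$ of $\Z[x]$ in which $\theta$ is a unit and whose order has all its prime factors in $\Pi$. We use three definitions.

1) The ring $\RR$ is \emph{thin} if for each $1\le r\le r_0$ the variable $Y_r=\sum_{i=0}^{L-1}X_{i+1}\theta^{ri}$ lies with probability at least $1/2$ in some set of at most $Q$ elements. Every ring with $|\RR|\le Q$ is thin.

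2) A character is \emph{cyclotomic} if it is trivial on an ideal $h(\theta)\RR$, where $h$ is a product, possibly empty, of polynomials $\Phi_e$ with $e\le2n^2$.

3) A random polynomial is \emph{long} if it is the sum of $\sum_{j\in I}X_jx^j$, for an interval $I$ of $3m$ indices, and an independent integer polynomial.

The first part of the next proof adapts Konyagin's estimate as presented in \cite{BV}. Combined with Lemma \ref{coll}, the lemma lets us use moduli of size $\exp(n^{1-o(1)})$ on average.

\begin{lemma}\label{four}
If $\RR$ is thin and $W$ is long, then
$$\frac1{|\RR|}\sum_{\chi\ \text{not cyclotomic}}|\EE\chi(W(\theta))|\le e^{-\lambda^3}\kappa(\RR).$$
\end{lemma}

\begin{proof}
Let $\chi$ be non-cyclotomic and put $T=(r_0+2)L$. Write $\chi(\theta^j)=e^{2\pi i\sigma_j}$ with $|\sigma_j|\le1/2$ for $0\le j<T$, and put $\sigma_j=0$ for $j\ge T$. We claim that
\begin{equation}\label{energy}
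\sum_j\sigma_j^2>\frac1{16H^2\lambda}.
\end{equation}
Suppose not, and let $\ell$ be the linear functional on $\mathbb R[x]$ with $\ell(x^j)=\sigma_j$. Fix $r\le r_0$. By Hoeffding's inequality, with probability at least $1-2T/n^2\ge3/4$,
$$\Big|\sum_{i=0}^{L-1}(X_{i+1}-\EE X_1)\sigma_{j+ri}\Big|<\frac12\qquad\text{for all }0\le j<T.$$
With probability at least $1/4$, both this holds and $Y_r$ lies in the set provided by thinness. So at least $\rho^{-L}/4>Q$ coefficient vectors have both properties, and two of them give the same $Y_r$.

Their difference is a non-zero polynomial $g_r$ of degree less than $L$, with coefficients in $[-2H,2H]$. It satisfies $g_r(\theta^r)=0$ and $|\ell(x^jg_r(x^r))|<1$ for all $j\geq0$. The number $\ell(x^jg_r(x^r))$ is an integer whenever $\deg x^jg_r(x^r)<T$, so in that case it is zero.

Let $h$ be the monic greatest common divisor of the $g_r(x^r)$ over $\mathbb Q$. By Lemma \ref{lac}(a), $h$ is a power of $x$ times a product of polynomials $\Phi_e$ with $e\le2n^2$. Write $h=\sum_ru_r(x)g_r(x^r)$. Reducing $u_r$ modulo $g_1$ for $r\ge2$, we may assume that every term has degree less than $(r_0+1)L$. Hence $\ell(x^jh)=0$, and so $\chi(\theta^jh(\theta))=1$, for $0\le j<L$.

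Now $g_1(\theta)=0$, and the leading coefficient of $g_1$ is prime to $|\RR|$. Therefore $1,\theta,\dots,\theta^{L-1}$ generate $\RR$ additively, and $\chi$ is trivial on $h(\theta)\RR$. This contradiction proves \eqref{energy}.

Let $b$ be the difference of two distinct values of $X_1$. Then $|\EE e^{2\pi itX_1}|\le\exp(-c\operatorname{dist}(bt,\Z)^2)$. Apply \eqref{energy} to the non-cyclotomic characters $\xi\mapsto\chi(b\theta^j\xi)$. An interval $I$ of $m$ indices contains at least $c\lambda^5$ disjoint intervals of length $T$, so
$$\Big|\EE\chi\Big(\sum_{j\in I}X_j\theta^j\Big)\Big|\le e^{-c\lambda^4}\le e^{-\lambda^3}.$$
The polynomial $W$ contains three disjoint blocks of $m$ indices. Use this bound for the first. For each of the other two, Parseval's identity says that the mean of $|\EE\chi|^2$ over all characters equals $\kappa(\RR)$. The Cauchy--Schwarz inequality finishes the proof.
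\end{proof}

In particular, if $|\RR|\le Q$ and all $\Phi_e(\theta)$ with $e\le2n^2$ are units, then only the trivial character is cyclotomic. For every long $W$ and every $\xi\in\RR$ we then have
\begin{equation}\label{equi}
\Big|\PP(W(\theta)=\xi)-\frac1{|\RR|}\Big|\le e^{-\lambda^3}\kappa(\RR).
\end{equation}

Call $\pi=(p,a)\in\mathcal Z$ \emph{regular} if $\kappa(\RR_\pi)\le n^5p^{-2}$, and write $J(W)$ for the image of $W$ in $\RR_\pi$. For regular $\pi$ and long $W$, \eqref{equi} gives
\begin{equation}\label{jet}
\tfrac12p^{-2}\le\PP(J(W)=\xi)\le2p^{-2}.
\end{equation}
Split $f=U+V$, where $U$ collects the terms of degree at most $n/2$. Each half contains at least $4m$ consecutive random coefficients. Let $\Omega_\pi$ be the set of $\alpha\in\overline\F_p\setminus\{0,a\}$ that are not roots of any $\Phi_e$ with $\varphi(e)\le K$.

\begin{lemma}\label{cond}
If $\pi$ is regular and $\alpha\in\Omega_\pi$, then for all $y$ and $\xi$
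$$\PP\big(U(\alpha)=y\ \big|\ J(U)=\xi\big)\le4n^{-6}.$$
The same holds for $V$.
\end{lemma}

\begin{proof}
By \eqref{jet} it suffices to show that $\PP(J(U)=\xi,\ U(\alpha)=y)\le2n^{-6}p^{-2}$. This event prescribes $U(\theta)$ in $\RR=\RR_\pi\times\F_p(\alpha)$, which is a quotient of $\Z[x]$ because $\alpha\ne a$.

Suppose that $\RR$ is thin, and apply the inversion formula. The characters trivial on $\RR_\pi\times\{0\}$ contribute $p^{-2}\PP(U(\alpha)=y)$, which is at most $n^{-6}p^{-2}$ by Lemma \ref{lac}(b). The other characters are not cyclotomic, since each ideal in definition 2) contains $\RR_\pi\times\{0\}$. By Lemma \ref{four} they contribute at most $e^{-\lambda^3}n^5p^{-2}$.

Suppose that thinness fails for some $r$. Let $\Sigma$ be the set of values that $Y_r$ takes with probability at least $1/Q$. Then $|\Sigma|\le Q$, so $\PP(Y_r\in\Sigma)<1/2$. Among the first $m$ random coefficients of $U$ choose $t=\lceil\lambda^2\rceil$ disjoint progressions of step $r$ and length $L$. Up to powers of $\theta$, their contributions to $U(\theta)$ are independent copies $Y^{(1)},\dots,Y^{(t)}$ of $Y_r$.

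For each $i$, conditioning on all the other coefficients shows that, with probability at most $1/Q$, the element $U(\theta)$ has the prescribed value and $Y^{(i)}\notin\Sigma$. All the $Y^{(i)}$ lie in $\Sigma$ with probability at most $2^{-t}$. Given the first $m$ random coefficients, $U$ is still long, so \eqref{jet} applies. The total is at most $t/Q+2^{1-t}p^{-2}\le2n^{-6}p^{-2}$.

The proof for $V$ is identical.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t3}]
For $\pi=(p,a)$ let $E_\pi$ be the event $f(a)\equiv f'(a)\equiv0\bmod p$, that is, $J(f)=0$. We first show that $E_\pi$ is likely to occur for some regular $\pi$.

At most $4n^4$ residues modulo $p$ have order at most $2n^2$. By Lemma \ref{coll} with $i=1$, the sum of $p^{-2}$ over the irregular pairs is at most $2n^{-2}$. Mertens' theorem therefore gives
$$\Lambda:=\sum_{\pi\text{ regular}}p^{-2}=\log(n/\lambda^{19})+O(1)\le\lambda.$$
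Let $k$ be an even integer in $[10\lambda,10\lambda+2]$, and let $e_i$ be the elementary symmetric functions of the terms of this sum. By \eqref{equi} for the rings $\RR_S$, and by Lemma \ref{coll},
$$\Big|\sum_{|S|=i}\PP\Big(\bigcap_{\pi\in S}E_\pi\Big)-e_i\Big|\le e^{-\lambda^3}(n^{3i}+1)\qquad(i\le k),$$
where $S$ runs over sets of regular pairs. Apply the Bonferroni inequalities, first to the events $E_\pi$ and then to independent events of probabilities $p^{-2}$. The probability that no regular $E_\pi$ occurs is at most
$$\sum_{i\le k}(-1)^ie_i+O(1/n)\le e^{-\Lambda}+\frac{\Lambda^{k+1}}{(k+1)!}+O(1/n)=O(\lambda^{19}/n).$$

Suppose now that $E_\pi$ occurs for a regular $\pi$. Since $p\nmid AB$, Lemma \ref{local} applies unless one of the following holds:

(a) $a$ is at least a triple root modulo $p$, or $p^2\mid f(a)$;

(b) $f$ has a multiple root in $\Omega_\pi$;

(c) $f'$ and some $\Phi_e$ with $\varphi(e)\le K$ have a common root in $\overline\F_p$.

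In case (a), $f$ vanishes in one of the local rings
$$\F_p[x]/((x-a)^3),\qquad\Z[x]/(p^2,\,p(x-a),\,(x-a)^2).$$
Each has $p^3$ elements and has $\RR_\pi$ as a quotient. By \eqref{equi} the probability is at most $2p^{-3}+2e^{-\lambda^3}n^5p^{-2}$. The sum over all regular pairs is $O(1/n)$.

For (b), condition on $J(U)=\xi$ and $J(V)=-\xi$. The halves $U$ and $V$ remain independent. By Lemma \ref{cond} we may apply Lemma \ref{mult} over $\overline\F_p$ with $N=n^4$ and $\Omega=\Omega_\pi$. So (b) has probability at most $34/n$ given $E_\pi$. By \eqref{jet}, the sum over all regular pairs of the probability that $E_\pi$ and (b) both occur is at most $68\Lambda/n$.

In case (c), $p$ divides $\Res(\Phi_e,f')$, which is at most $(Hn^2)^K<p$ in absolute value. Hence $\Phi_e\mid f'$ in $\Z[x]$, an event that does not depend on $\pi$. Once the $X_j$ with $e\nmid j$ are frozen, it prescribes the value of $\sum_{e\mid j}jX_j$.

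The law of $X_j$ is a mixture in which a fair choice between two fixed values has positive weight. Outside an event of probability $e^{-cn/e}$, this component is used for at least $cn/e$ of the indices divisible by $e$. Theorem \ref{ss} then bounds the probability that $\Phi_e\mid f'$ by $O((e/n)^{3/2})$. Summing over $e\le2K^2$ gives $O(\lambda^5n^{-3/2})$.

Adding the four estimates proves the theorem.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t1}(ii) and Corollary \ref{c1}]
Part (ii) of Theorem \ref{t1} is immediate from Theorem \ref{t3}.

If $\disc f$ is not a square, the Galois group is not contained in $A_n$. If it also contains $A_n$, it equals $S_n$. In the setting of Corollary \ref{c1}(i), the group contains $A_n$ with probability $1-O(n^{-c})$ by \cite{BKK}. We apply Theorem \ref{t1}(ii) after conditioning on the constant term, which takes finitely many values.

Under GRH, by \cite{BV}, the polynomial $f$ is irreducible and its group contains $A_n$ with probability tending to one. For coefficients uniform in $\{0,1\}$ and $A=B=1$, this probability is $1-\sqrt{2/(\pi n)}+O(1/n)$. Corollary \ref{c1}(ii) follows in the same way.
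\end{proof}

\begin{thebibliography}{BKK}

\bibitem[AP]{AP} E. Abakumov and A. Poltoratski, \emph{Pseudocontinuation and cyclicity for random power series}, J. Inst. Math. Jussieu 7 (2008).

\bibitem[BG]{BG} L. Bary-Soroker and N. Goldgraber, \emph{Full Galois groups of polynomials with slowly growing coefficients}, arXiv preprint (2024).

\bibitem[BKK]{BKK} L. Bary-Soroker, D. Koukoulopoulos and G. Kozma, \emph{Irreducibility of random polynomials: general measures}, Invent. Math. 233 (2023).

\bibitem[BK]{BK} L. Bary-Soroker and G. Kozma, \emph{Irreducible polynomials of bounded height}, Duke Math. J. 169 (2020).

\bibitem[BV]{BV} E. Breuillard and P. Varj\'u, \emph{Irreducibility of random polynomials of large degree}, Acta Math. 223 (2019).

\bibitem[D]{D} E. Dobrowolski, \emph{On a question of Lehmer and the number of irreducible factors of a polynomial}, Acta Arith. 34 (1979).

\bibitem[ESZ]{ESZ} J. Ellenberg, J. Solymosi and J. Zahl, \emph{New bounds on curve tangencies and orthogonalities}, Discrete Analysis (2016).

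\bibitem[K]{K} S. Konyagin, \emph{On the number of irreducible polynomials with $0,1$ coefficients}, Acta Arith. 88 (1999).

\bibitem[OP]{OP} A. Odlyzko and B. Poonen, \emph{Zeros of polynomials with $0,1$ coefficients}, Enseign. Math. 39 (1993).

\bibitem[P]{P} B. Poonen, \emph{Squarefree values of multivariable polynomials}, Duke Math. J. 118 (2003).

\bibitem[SS]{SS} A. S\'ark\"ozy and E. Szemer\'edi, \emph{\"Uber ein Problem von Erd\H os und Moser}, Acta Arith. 11 (1965).

\end{thebibliography}

\end{document}
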